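\documentclass[11pt]{article}

\usepackage[margin=1.0in]{geometry}
\usepackage{amsmath,amsthm,amsfonts}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}

\newcommand{\ceil}[1]{\left\lceil #1 \right\rceil}
\newcommand{\floor}[1]{\left\lfloor #1 \right\rfloor}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\title{Optimal Mergeable Quantile Sketches\\ for Every Failure Probability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper determines the space complexity of quantile sketching in the comparison model, both for streams and under arbitrary merges.
A sketch of $n$ items must estimate the rank of a query to within $\eps n$, with failure probability at most $\delta$.
Karnin, Lang and Liberty achieved size $O((1/\eps)\log\log(1/\delta))$ for streams and $O((1/\eps)\log^2\log(1/\delta))$ with merges.
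Their streaming bound was known to be optimal only for extremely small $\delta$.
We show that, for all small enough $\eps$ and every $\delta\le 1/3$, the optimal size is $\Theta((1/\eps)\min\{\log(\eps n),\log\log(1/\delta)\})$, and that a fully mergeable sketch attains it.
To answer all queries simultaneously, the optimal size is the same expression with $\eps\delta$ in place of $\delta$.
In particular, approximating all quantiles of a long stream with constant probability takes $\Theta((1/\eps)\log\log(1/\eps))$ items, which closes the gap they left open.
The upper bound rests on a deterministic mergeable summary of size $O((1/\eps)\log(\eps n))$, where the best previous size was $O((1/\eps)\log^2(\eps n))$.
\end{abstract}

\section{Introduction}
Let $x_1,\ldots,x_n$ be items from a totally ordered universe.
The rank $R(x)$ of a query $x$ counts the items that are at most $x$.
A quantile sketch keeps a few of the items and uses them to produce an estimate $\tilde R(x)$.
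As in \cite{KLL}, there are two guarantees one may ask for.

\begin{definition}
A sketch solves the single quantile problem if, for every input and every fixed query $x$, the error $|\tilde R(x)-R(x)|$ exceeds $\eps n$ with probability at most $\delta$.
\end{definition}

\begin{definition}
A sketch solves the all quantiles problem if, for every input, the error $\max_x|\tilde R(x)-R(x)|$ exceeds $\eps n$ with probability at most $\delta$.
\end{definition}

Logarithms are to base $2$. Inside asymptotic notation, $\log z$ stands for $\log\max\{z,2\}$.

\subsection{Related Work}
Manku, Rajagopalan and Lindsay (MRL) \cite{MRL}, extending Munro and Paterson \cite{MP}, gave a deterministic sketch of size $O((1/\eps)\log^2(\eps n))$.
Greenwald and Khanna (GK) \cite{GK} reduced this to $O((1/\eps)\log(\eps n))$, and simpler versions of their sketch appear in \cite{AJPS,GSWY}.
Randomization removes the dependence on $n$ \cite{ACHPWY,FO}.
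The best randomized bounds are due to Karnin, Lang and Liberty (KLL) \cite{KLL}: $O((1/\eps)\log\log(1/\delta))$ for a single quantile and $O((1/\eps)\log\log(1/\eps\delta))$ for all quantiles.

\paragraph{Mergeability:}
Distributed data calls for sketches that can be combined \cite{ACHPWY}.

\begin{definition}
A sketch is (fully) mergeable if its size and error guarantees hold when it is built from single-item sketches by any binary tree of merge operations. The tree does not depend on the random bits.
\end{definition}

A stream is the special case in which every merge adds one item.
Agarwal et al.\ \cite{ACHPWY} conjectured that GK is not mergeable.
The smallest deterministic mergeable sketch in the comparison model has remained MRL; see the recent account of Domes and Vesel\'y \cite{DV}, who study relative error.
The optimal version of KLL calls GK, and its mergeable version, which relies on MRL instead, has size $O((1/\eps)\log^2\log(1/\delta))$.

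\paragraph{Model:}
We work in the comparison model.
A sketch holds some input items and some auxiliary data.
It learns about items only by comparing those it holds with each other, with an arriving item, or with the query, and it cannot recover a discarded item.
Its \emph{size} is the largest number of items it holds between operations.
Our lower bounds allow unlimited auxiliary data, while our sketches need only $O(1)$ counters of $O(\log n)$ bits for each unit of size.
For integers from a bounded universe, other bounds are possible \cite{SBAS,GSW}.

\paragraph{Lower bounds:}
Hung and Ting \cite{HT} proved that deterministic sketches need $\Omega((1/\eps)\log(1/\eps))$ items, and Cormode and Vesel\'y \cite{CV} proved the tight bound $\Omega((1/\eps)\log(\eps n))$.
The randomized lower bounds in \cite{KLL,CV} are derived from these by taking $\delta<1/n!$, so that one choice of random bits works for all inputs.
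They do not apply when $\delta$ is a constant or $n$ is large.
For all quantiles and constant $\delta$, this left a gap between $\Omega(1/\eps)$ and $O((1/\eps)\log\log(1/\eps))$, which is pointed out at the end of \cite{KLL}.

\subsection{Main Contribution}
We remove the extra factor from the mergeable upper bound and the restriction on $\delta$ from the lower bound.

\begin{theorem}\label{thm:main}
Let $0<\eps\le 1/240$, $0<\delta\le 1/3$ and $n\ge 1/\eps$.
In the comparison model, the optimal sketch sizes for the single quantile and all quantiles problems on $n$ items are, respectively,
\[
\Theta\left(\frac1\eps\min\left\{\log(\eps n),\ \log\log\frac1\delta\right\}\right)
\qquad\text{and}\qquad
\Theta\left(\frac1\eps\min\left\{\log(\eps n),\ \log\log\frac1{\eps\delta}\right\}\right).
\]
The upper bounds are attained by mergeable sketches. The lower bounds hold already for streams whose length is known in advance.
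\end{theorem}

The first step, in Section~\ref{sec:det}, is a deterministic mergeable summary.
Like GK, it keeps upper and lower bounds on ranks, which may differ by at most an error budget $u$.
Unlike GK, it does not set the budget to $\eps n$.
Budgets add under merges, and a budget is raised only when the summary is over capacity and no item can be deleted.
We find a potential that is superadditive under merges, never drops under deletions, and gains $\Omega(k)$ whenever a summary of capacity $k$ raises its budget.
The potential is always $O(n\log(u+1))$, so $u=O((n/k)\log(n/k))$ for every merge tree.

The second step, in Section~\ref{sec:rand}, puts this summary in the place that GK occupies in the KLL sketch.
The result is mergeable, has size $O((1/\eps)\log\log(1/\delta))$, and needs no knowledge of $n$.

The third step, in Section~\ref{sec:lb}, is the lower bound.
We use the nested streams of \cite{CV}, but nest them at random, without looking at the sketch.
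On such a stream of $2^d$ items, a sketch of size $O(d)$ is likely to lose track of where a constant fraction of the items lie relative to the query.
Their positions are still random, and with probability at least $2^{-2^d}$ they all fall on the side that hurts most.
Interleaving $\Theta(1/\eps)$ such streams multiplies the required size by $\Theta(1/\eps)$, and gives that many conditionally independent chances to fail.

The $\log(\eps n)$ term in Theorem~\ref{thm:main} uses an upper bound on $n$ to choose the capacity.
Section~\ref{sec:unknown} shows that a deterministic mergeable sketch cannot do without one, and determines which sizes are possible in its absence.
Table~\ref{tab} compares the bounds.

\begin{table}[ht]
\centering\footnotesize
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|c|c|c|c|}\hline
 & Single quantile & All quantiles & Randomized & Mergeable\\ \hline
MRL \cite{MRL} & $(1/\eps)\log^2(\eps n)$ & $(1/\eps)\log^2(\eps n)$ & No & Yes\\ \hline
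GK \cite{GK} & $(1/\eps)\log(\eps n)$ & $(1/\eps)\log(\eps n)$ & No & No\\ \hline
KLL \cite{KLL} & $(1/\eps)\log^2\log(1/\delta)$ & $(1/\eps)\log^2\log(1/\eps\delta)$ & Yes & Yes\\ \hline
KLL \cite{KLL} & $(1/\eps)\log\log(1/\delta)$ & $(1/\eps)\log\log(1/\eps\delta)$ & Yes & No\\ \hline
This paper & $(1/\eps)\log(\eps n)$ & $(1/\eps)\log(\eps n)$ & No & Yes\\ \hline
This paper & $(1/\eps)\log\log(1/\delta)$ & $(1/\eps)\log\log(1/\eps\delta)$ & Yes & Yes\\ \hline
\end{tabular}
\caption{Sketch sizes up to constant factors. The deterministic mergeable sketches are given an upper bound on $n$. By Theorem~\ref{thm:main}, the smaller of the last two rows is optimal in each of the two problems.}
\label{tab}
\end{table}

\section{Algorithm and Analysis}\label{sec:det}
The rank bounds below, and the way they are combined, come from Greenwald and Khanna \cite{GK,GK04}.
Treating the left and right neighbors of an item symmetrically is an idea of Gribelyuk et al.\ \cite{GSWY}.
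The analysis is loosely in the spirit of barrier arguments such as \cite{BSS}.

A summary of $n$ items consists of input items $z_1\le\cdots\le z_m$, positive integer weights $p_i$ and $q_i$ with $\sum p_i=\sum q_i=n$, and an integer budget $u\ge0$.
Write $P_i=p_1+\cdots+p_i$ and $Q_i=q_1+\cdots+q_i$.
For $0\le i\le m$, \emph{gap} $i$ is the place after the first $i$ stored items, and a query falls in gap $i$ if exactly $i$ stored items are at most the query.
Define the \emph{slack} of gap $i$ and of item $z_i$ by
\[
b_i=u-(Q_i-P_i),\qquad a_i=b_{i-1}+p_i=b_i+q_i .
\]
Note that $b_0=b_m=u$. The summary maintains the invariants
\begin{equation}\label{inv}
P_i\le R(x)\le Q_i\ \text{ for $x$ in gap $i$},\qquad 0\le b_i\le u,\qquad a_i\le u+1 .
\end{equation}
It answers a query in gap $i$ with $(P_i+Q_i)/2$, so its error is at most $u/2$.
A single item is summarized by $p_1=q_1=1$ and $u=0$. There are three operations.

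\begin{description}
\item[Union.] Merge the two sorted lists, keeping the order within each. Keep all weights and add the budgets.
Each new gap lies in one gap of each list, and its values of $P$, $Q$ and $b$ are the sums of theirs.
The slack of an item grows by the slack of the gap of the other list in which it lands. So \eqref{inv} is preserved.

\item[Deletion.] For $1<i<m$, remove $z_i$, add $p_i$ to $p_{i+1}$, and add $q_i$ to $q_{i-1}$.
Gaps $i-1$ and $i$ fuse into a gap with rank bounds $P_{i-1}$ and $Q_i$ and with slack $a_i-p_i-q_i$. All other slacks are unchanged.
Call $z_i$ \emph{loose} if $a_i\ge p_i+q_i$ and \emph{tight} otherwise. Deleting a loose item preserves \eqref{inv}.

\item[Increment.] Add $1$ to $u$. This adds $1$ to every slack and preserves \eqref{inv}.
\end{description}

Call $z_i$ \emph{removable} if $1<i<m$, it is loose, and $a_i\le\max\{a_{i-1},a_{i+1}\}$.
The algorithm is given integer capacities $6\le k_0\le k_1\le\cdots$. The main case is that they all equal one number $k$.
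Let $j(u)=\floor{\log(u+1)}$. To merge two summaries, do the following.
\begin{quote}
Take their union. While $m>k_{j(u)}$, delete a removable item if there is one, and otherwise increment $u$.
\end{quote}
The loop ends: once $u\ge n$ every item is loose, and then one of $z_2,z_3$ is removable.

We analyze the algorithm through the product below, whose logarithm is the potential described in the introduction:
\[
\Pi=\prod_{i=1}^m \frac{a_i!}{b_{i-1}!}\;p_i!\;q_i! \ .
\]
Here $a_i!/b_{i-1}!=(b_{i-1}+1)\cdots(b_{i-1}+p_i)$ rewards slack.
The other two factorials reward concentrating weight on few items, and they pay for the slack that a deletion uses up.

\begin{lemma}\label{lem:pot}
\begin{enumerate}
\item[(a)] Every summary satisfies $1\le\Pi\le(u+1)^{3n}$.
\item[(b)] The value of $\Pi$ for a union is at least the product of its values for the two parts.
\item[(c)] Deleting a removable item does not decrease $\Pi$.
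\item[(d)] If $m>k\ge6$ and no item is removable, an increment multiplies $\Pi$ by at least $2^{k/3}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) By \eqref{inv}, $p_i,q_i\le a_i\le u+1$. So $\Pi$ is a product of $3n$ integers between $1$ and $u+1$.

(b) Each item keeps its weights, and the slack of the gap to its left does not decrease.

(c) Suppose $z_i$ is deleted. Put $p=p_i$, $q=q_i$ and $\beta=a_i-p-q\ge0$, so that $b_{i-1}=\beta+q$ and $b_i=\beta+p$.
The deletion multiplies $\Pi$ by
\[
\binom{p+p_{i+1}}{p}\binom{q+q_{i-1}}{q}\frac{(\beta+p)!\,(\beta+q)!}{\beta!\,(\beta+p+q)!}.
\]
We have $a_{i+1}-a_i=p_{i+1}-q$ and $a_{i-1}-a_i=q_{i-1}-p$.
One of these is nonnegative, so one of the two binomial coefficients is at least $\binom{p+q}{p}$. The multiplier is therefore at least
\[
\binom{p+q}{p}\frac{(\beta+p)!\,(\beta+q)!}{\beta!\,(\beta+p+q)!}
=\prod_{t=1}^{p}\frac{(q+t)(\beta+t)}{t(\beta+q+t)}
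=\prod_{t=1}^{p}\left(1+\frac{q\beta}{t(\beta+q+t)}\right)\ge1 .
\]

(d) The increment multiplies $\Pi$ by $\rho=\prod_i (a_i+1)/(b_{i-1}+1)$. Since $b_0=b_m$,
\[
\rho^2=\prod_{i=1}^m\frac{(a_i+1)^2}{(b_{i-1}+1)(b_i+1)} .
\]
Every factor is at least $1$.
If $z_i$ is tight, then $(b_{i-1}+1)+(b_i+1)=2a_i-p_i-q_i+2\le a_i+1$, and its factor is at least $4$ by the AM--GM inequality.
In each pair $(z_2,z_3),(z_4,z_5),\ldots$ of interior items, an item of smaller slack is tight, since otherwise it would be removable.
There are $\floor{(m-2)/2}\ge(k-2)/2\ge k/3$ such pairs.
\end{proof}

\begin{theorem}\label{thm:det}
The summary above is deterministic and mergeable, with the following guarantees for all queries.
\begin{enumerate}
\item[(i)] If all capacities equal $k$, it stores at most $k$ items, and its error on $n$ items is at most $\eps n$ whenever $k\ge(9/\eps)\log(1+\eps n)$.
\item[(ii)] If $\sum_{j\ge0}1/k_j\le\eps/9$, then for every $n$ its error is at most $\eps n$ and it stores at most $k_{\floor{\log(1+\eps n)}}$ items.
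\end{enumerate}
\end{theorem}
\begin{proof}
Let $f$ be the continuous function with $f(0)=0$ and slope $3/k_j$ on $[3j,3j+3]$. It is increasing and concave.
We claim that every summary that arises satisfies
\[
u\le n\,f\!\left(\frac{\log\Pi}{n}\right).
\]
This holds for a single item.
A union preserves it by Lemma~\ref{lem:pot}(b) and concavity, and a deletion preserves it by Lemma~\ref{lem:pot}(c).
Consider an increment from $u$ to $u+1$, and let $j=j(u)$, so that $u+2\le2^{j+1}$.
The argument of $f$ grows by at least $k_j/(3n)$ by Lemma~\ref{lem:pot}(d), and stays at most $3(j+1)$ by Lemma~\ref{lem:pot}(a).
In that range $f$ has slope at least $3/k_j$, so the right side grows by at least $1$. This proves the claim.

By Lemma~\ref{lem:pot}(a) it follows that $u\le nf(3\log(u+1))$.
In case (ii), $f\le\sum_j9/k_j\le\eps$, so $u\le\eps n$, which gives both the error and the size.
In case (i), the inequality reads $u\le(9n/k)\log(u+1)$.
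The function $\log(1+t)/t$ is strictly decreasing, so $u>\eps n$ would imply $k<(9/\eps)\log(1+\eps n)$.
\end{proof}

Taking $k_j=\Theta((1/\eps)(j+1)\log^2(j+2))$ in (ii) gives size $O((1/\eps)\log(\eps n)\log^2\log(\eps n))$ with no bound on $n$ given.

\section{Gaining Space Optimality; Keeping Mergeability}\label{sec:rand}
We now remove the dependence on $n$.
The design is that of \cite{KLL}: a sampler feeds a hierarchy of the randomized compactors of \cite{ACHPWY}, with geometrically growing capacities, and deterministic summaries watch two heights near the top.
We use Theorem~\ref{thm:det} for those summaries, and a sampler that conserves weight exactly.
We give the full analysis, since it has to cover every merge tree.

Let $K=\ceil{2/\eps}$ and $s=\ceil{\log_{4/3}(9\ln(2/\delta))}$. For a sketch of $n$ items define
\[
H=\max\{0,\floor{\log(n/K)}\},\qquad \ell=\max\{0,\,H-2s-\ceil{\log K}\},\qquad c_h=\ceil{K(2/3)^{H-h}} .
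\]
The sketch has buffers $B_\ell,\ldots,B_H$, where items in $B_h$ have weight $2^h$.
It also has a sampler, which is empty or holds one item of integer weight less than $2^\ell$. These weights sum to $n$.
Finally, for each nonnegative multiple $h$ of $s$ with $H-2s<h\le H$, it has a summary $T_h$ from Theorem~\ref{thm:det}(i), with $k=27Ks$.
The input of $T_h$ consists of all items that entered a buffer of height $h$ during the construction of this sketch, whether or not they are still there.
The sketch of a single item has that item in $B_0$ and in $T_0$. A merge has three steps.

\begin{enumerate}
\item Compute $H$ and $\ell$ for the combined $n$. Concatenate buffers of equal height. Discard the summaries $T_h$ with $h\le H-2s$ and merge the others by height, treating a missing one as empty.

\item Feed the items of the two old samplers and of all buffers below $\ell$ to an empty sampler, which keeps the first item it receives.
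When it holds an item of weight $v$ and receives one of weight $w$, it keeps one of them, with probabilities $v/(v+w)$ and $w/(v+w)$, and gives it weight $v+w$.
If this is at least $2^\ell$, it \emph{emits} a copy of the item into $B_\ell$ and lowers the weight by $2^\ell$, becoming empty if no weight remains.

\item For $h=\ell,\ldots,H-1$ in turn, \emph{compact} $B_h$ if it has at least $2c_h$ items.
That is, leave one item in place if their number is odd, and sort the rest. By a fair coin, move those in odd positions or those in even positions to $B_{h+1}$, and discard the other half.
\end{enumerate}
An item that enters $B_h$ in step 2 or 3 is also inserted into $T_h$, if the sketch keeps a summary at that height.

The values $H$ and $\ell$ never decrease on the way up the merge tree.
Hence a summary that is missing in step 1 and still needed belongs to a height that its sketch never reached, so it is indeed empty.
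Also, weight that leaves a height never returns to it. So over the whole tree, at most $n/2^h$ items enter buffers of height $h$.

Since $n<K2^{H+1}$, the top buffer has fewer than $2K$ items.
All buffers together hold at most $\sum_h2c_h=O(K+s)$ items, and there are at most two summaries $T_h$. The size is therefore $O(Ks)$.

To answer a query, let $g$ be the smallest nonnegative multiple of $s$ that exceeds $H-2s$. Note that $\ell\le g\le H$.
The estimate $\tilde R(x)$ is the weight of the items at most $x$ in the sampler and in the buffers below $g$, plus $2^g$ times the estimate of $T_g$.

\begin{lemma}[Freedman \cite{Freedman}]\label{lem:freedman}
Let $X_1,\ldots,X_t$ be martingale differences with $|X_i|\le B$, whose conditional variances always sum to at most $V$. Then for $\tau>0$,
\[
\Pr\left[\Big|\sum_iX_i\Big|\ge\tau\right]\le2\exp\left(-\frac{\tau^2}{2V+2B\tau/3}\right).
\]
\end{lemma}

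\begin{theorem}\label{thm:rand}
The single quantile problem has a mergeable sketch of size $O((1/\eps)\log\log(1/\delta))$ that needs no knowledge of $n$.
\end{theorem}
\begin{proof}
Fix the input, the merge tree and the query $x$. Let $H,\ell,g,c_h$ be the values at the root, and put $\tau=n/K$.
Order the merges in time, with all single-item sketches present from the start.
At any moment, let $Y$ be the weighted multiset of all items in samplers or at heights below $g$, together with all items that have entered height $g$ so far, at weight $2^g$.
No sampler emits above height $g$, so $Y$ always has total weight $n$. Initially $Y$ is the input.
Let $R_Y(x)$ be the weighted rank of $x$ in the final $Y$.

The summary $T_g$ has $n'\le n/2^g<K4^s$ input items, and $27Ks\ge9K\log(1+4^s)$.
By Theorem~\ref{thm:det}(i) its error is at most $n'/K$. Hence $|\tilde R(x)-R_Y(x)|\le\tau$.
If $g=0$ then $Y$ never changes and we are done. Otherwise $g\le H-s$ and $2^H\le\tau$.

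The rank of $x$ in $Y$ changes only through sampler choices and compactions below height $g$.
Each change has conditional mean zero and absolute value at most $2^g\le2^{-s}\tau$. We bound the variances.

A compaction at height $h$ changes the rank by $0$ or $\pm2^h$.
It consumes at least $2c_h$ items, because the thresholds in smaller sketches are no smaller than those at the root.
So the compactions contribute at most
\[
\sum_{h<g}\frac{n}{2^{h+1}c_h}\,4^h\le\frac{n2^H}{2K}\sum_{h<g}\left(\frac34\right)^{H-h}\le\frac32\left(\frac34\right)^s\tau^2 .
\]

A sampler choice between weights $v$ and $w$ has variance at most $vw$.
There are no such choices if $\ell=0$, so assume $\ell>0$, which gives $2^\ell\le4^{-s}\tau/K$.
Let $Z$ be the sum of the squared weights in the multiset defined like $Y$, but with $\ell$ in place of $g$.
A sampler choice raises $Z$ by $2vw$, and a compaction does not lower it.
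An emission at height $h$ lowers it by at most $2\cdot4^h$, and there are at most $n/2^h$ of these.
At the end $Z\le n2^\ell$. Therefore
\[
2\sum vw\le n2^\ell+\sum_{h\le\ell}2n2^h\le5n2^\ell\le5\cdot4^{-s}\tau^2 .
\]

Lemma~\ref{lem:freedman} now applies with $V=4(3/4)^s\tau^2$ and $B=2^{-s}\tau$, and gives
\[
\Pr\left[|R_Y(x)-R(x)|\ge\tau\right]\le2\exp\left(-(4/3)^s/9\right)\le\delta .
\]
Outside this event the total error is at most $2\tau\le\eps n$.
\end{proof}

\begin{corollary}\label{cor:all}
The all quantiles problem has a mergeable sketch of size $O((1/\eps)\log\log(1/\eps\delta))$ that needs no knowledge of $n$.
\end{corollary}
\begin{proof}
Both $R$ and $\tilde R$ are nondecreasing, vanish below the smallest input value, and jump only at input values.
Sort the input values into at most $\ceil{1/\eps}$ classes according to $\ceil{R(x)/(\eps n)}$.
If the error is at most $\eps n$ at the smallest and the largest value of every class, then it is at most $2\eps n$ everywhere.
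Apply Theorem~\ref{thm:rand} with failure probability $\delta/(2\ceil{1/\eps})$, take a union bound, and rescale $\eps$.
\end{proof}

Theorem~\ref{thm:det}(i), Theorem~\ref{thm:rand} and Corollary~\ref{cor:all} give the upper bounds in Theorem~\ref{thm:main}.

\section{Tightness of the Result}\label{sec:lb}

\subsection{Streams with Any Failure Probability}
The recursive nesting below, and the accounting of space level by level, follow Cormode and Vesel\'y \cite{CV}.
Their adversary inspects the sketch before deciding where to continue. Ours is a fixed distribution.

Let $d\ge100$ and $N=2^d$. The stream consists of $r$ independent \emph{lanes} of $N$ items each.
The items of a lane are the leaves of a complete binary tree of depth $d$, numbered $1,\ldots,N$ from left to right.
The stream has $N$ rounds, and round $t$ presents leaf $t$ of every lane.
A node \emph{ends} in the round in which its last leaf arrives.
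For an internal node $v$, write $v'$ and $v''$ for its left and right children, and $|v'|$ for the number of leaves below $v'$.

Every internal node $v$ makes two independent draws.
It is \emph{marked} with probability $1/d$, and it picks a uniformly random leaf $y(v)$ below $v'$.
These draws define, for each node $v$, an ordering $\sigma(v)$ of the leaves below it and a \emph{cut} that splits $\sigma(v)$ into a prefix and a suffix.
\begin{itemize}
\item For a leaf, the prefix is empty.
\item For an internal node, $\sigma(v)$ is obtained by inserting all of $\sigma(v'')$ at the cut of $\sigma(v')$.
If $v$ is unmarked, it inherits the cut of $\sigma(v'')$. If $v$ is marked, its cut is immediately before $y(v)$.
\end{itemize}
The values in a lane increase along $\sigma(\mathrm{root})$, and the \emph{query} of the lane is a new value placed at the cut of the root.
Each lane lies entirely below the next one.

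Two leaves with lowest common ancestor $v$ are ordered by the cut of $\sigma(v')$.
Consequently, the order of the items in the first $t$ rounds depends only on draws at nodes that end before round $t$.

Fix a deterministic streaming sketch of size $S\le rd$.
For an internal node $v$, look at the memory just after the round in which $v$ ends, and let $s_v$ be the number of stored leaves below $v'$.
List the leaves below $v'$ in increasing order. Break the list after each stored leaf, and also at the place where $\sigma(v'')$ was inserted.
This gives at most $s_v+2$ \emph{groups}. Each group is consecutive in $\sigma(v)$, and only its last member can be stored.
Let $G_v$ be the size of the group containing $y(v)$.

Call $v$ \emph{active} if it is marked and none of its proper ancestors is.
The \emph{width} of a lane is $W=\sum(G_v-1)$, summed over its active nodes.
These nodes have disjoint subtrees, so their values $G_v$ sum to at most $N/2$.
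Call a lane \emph{wide} if $W\ge N/60$.

\begin{lemma}\label{lem:wide}
The expected fraction of wide lanes is at least $1/30$.
\end{lemma}
\begin{proof}
In this proof, sums over $v$ run over the internal nodes of all lanes, so that $\sum_v|v'|=rdN/2$.
If leaf $t$ lies below $v''$, then the $s_v$ leaves counted for $v$ are in memory after round $t$.
For a given $t$, the nodes $v$ with this property have disjoint subtrees $v'$.
Summing over rounds gives $\sum_v|v'|s_v\le NS\le rdN$. By the Cauchy--Schwarz inequality,
\[
\sum_v\frac{|v'|}{s_v+2}\ge\frac{(rdN/2)^2}{rdN+rdN}=\frac{rdN}{8}.
\]

The groups of $v$ and the number $s_v$ depend only on draws at nodes that end before $v$ does.
They are therefore independent of $y(v)$ and of the marks of $v$ and its ancestors.
Given the groups and $s_v$, the node $v$ is active with probability at least $(1/d)(1-1/d)^{d-1}\ge1/(ed)$.
Independently of that, $G_v$ has mean at least $|v'|/(s_v+2)$, again by Cauchy--Schwarz.
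Hence $\E\sum_{v\text{ active}}G_v\ge rN/(8e)$.

The expected number of active nodes is at most $rN/d$.
So the average width of a lane has expectation at least $N/(8e)-N/100\ge N/30$.
If a fraction $\theta$ of the lanes is wide, the average width is at most $N/60+\theta N/2$. Thus $\E\,\theta\ge1/30$.
\end{proof}

Given an outcome $\omega$ of all the draws, its \emph{box} is the set of outcomes obtained by replacing $y(v)$, for every active $v$, by any leaf of the same group.

\begin{lemma}\label{lem:box}
The sketch sees the same comparison results, and gives the same answers to the $r$ queries, on all outcomes in a box.
The boxes partition the outcomes. Conditioned on a box, the leaves $y(v)$ of the active nodes are independent and uniform in their groups.
\end{lemma}
\begin{proof}
In one lane, let $v_1,\ldots,v_t$ be the active nodes together with the leaves that have no marked ancestor, from left to right.
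Their subtrees partition the lane into consecutive intervals of time.
All their proper ancestors are unmarked, so by induction over these ancestors the lane is ordered as
\begin{equation}\label{order}
\mathrm{prefix}(v_1),\ \ldots,\ \mathrm{prefix}(v_t),\ \text{query},\ \mathrm{suffix}(v_t),\ \ldots,\ \mathrm{suffix}(v_1).
\end{equation}
Within the box of $\omega$, the orderings $\sigma(v_i)$ are fixed and only the cuts of active nodes move.
So a comparison can change only if it is between a leaf that such a cut moves across, below some $v_i$, and either the query or a leaf below a later $v_j$.
A leaf that the cut moves across belongs to the group of $y(v_i)$ and is not its last member.
In the run on $\omega$ it has been discarded by the close of the round in which $v_i$ ends, so this comparison is never made.
By induction on time, the run is the same on every outcome in the box.

It follows that all these outcomes have the same groups at active nodes, and hence the same box.
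They have the same marks, so they are equally likely.
\end{proof}

\begin{lemma}\label{lem:fail}
Say that a lane fails if the error on its query is at least $N/120$.
A uniformly random lane fails with probability at least $2^{-N}/30$.
Some lane fails with probability at least $\frac1{120}\min\{1,\,r2^{-N}/60\}$.
\end{lemma}
\begin{proof}
Condition on a box. This fixes the widths and the answers of the sketch.
By \eqref{order}, the rank of the query of a lane is a constant plus the lengths of the prefixes of its active nodes.
Consider two events: every active $y(v)$ in the lane is first in its group, or every one is last.
The ranks in these two events differ by $W$, so a wide lane fails in at least one of them.
Each event has conditional probability $\prod1/G_v\ge2^{-\sum G_v}\ge2^{-N}$.
Thus every wide lane fails with conditional probability at least $2^{-N}$, and by Lemma~\ref{lem:box} different lanes fail independently.

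The first claim now follows from Lemma~\ref{lem:wide}.
That lemma also shows that, with probability at least $1/60$, at least $r/60$ lanes are wide.
In that case some lane fails with probability at least $1-\exp(-r2^{-N}/60)\ge\frac12\min\{1,\,r2^{-N}/60\}$.
\end{proof}

\begin{theorem}\label{thm:lb}
Under the assumptions of Theorem~\ref{thm:main}, every randomized comparison based sketch for streams of length $n$ has size at least the bounds stated there.
\end{theorem}
\begin{proof}
We first check that the size $S$ is $\Omega(1/\eps)$.
Fix a stream of $n$ distinct items, and choose the query uniformly among the $n+1$ intervals they define.
For fixed random bits the answer takes at most $S+1$ values, and each is correct for at most $2\eps n+1\le3\eps n$ intervals.
Hence $3\eps n(S+1)\ge2n/3$, as required.

Now let $r=\floor{1/(240\eps)}\ge1/(480\eps)$. Suppose that $d\ge100$, that $N=2^d\le\eps n$, and that $S\le rd$.
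To run the sketch on $rN$ items, present each of them $w=\floor{n/(rN)}$ times in a row, and pad the stream to length $n$ with items larger than all items and queries.
This multiplies the ranks of the queries by $w$, and $\eps n<2\eps wrN\le wN/120$.
Dividing the answers by $w$ gives a sketch of size at most $S$ for $rN$ items, whose error is less than $N/120$ whenever the original error is at most $\eps n$.
Lemma~\ref{lem:fail} applies to each fixing of the random bits. By averaging, each of its two bounds holds for the randomized sketch on some fixed input.

For a single quantile this gives $\delta\ge2^{-N}/30$, which is false if $N\le\log(1/\delta)-5$.
So $S>rd$ whenever
\[
d\ge100\quad\text{and}\quad 2^d\le\min\{\eps n,\ \log(1/\delta)-5\}.
\]
Taking the largest such $d$ proves the bound. If there is no such $d$, the claimed bound is $O(1/\eps)$ and was proved above.

For all quantiles we may assume $\delta<1/120$, since the pointwise median of a constant number of independent sketches achieves this.
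Lemma~\ref{lem:fail} then gives $\delta\ge r2^{-N}/7200$.
This is false if $N\le\log(1/\eps\delta)-22$, because $480\cdot7200<2^{22}$. We choose $d$ as before.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

\subsection{Deterministic Merges without a Bound on the Input Size}\label{sec:unknown}
For streams, GK has size $O((1/\eps)\log(\eps n))$ without being told anything about $n$.
With merges, Theorem~\ref{thm:det}(ii) needs the slightly larger capacities that make $\sum1/k_j$ converge.
We show that this is necessary.
Here a merge is a function of the auxiliary data of the two sketches and the relative order of their stored items.

\begin{theorem}\label{thm:unknown}
Let $\eps\le1/8$. Suppose that, for every $n$, a deterministic comparison based mergeable sketch has error at most $\eps n$ and stores at most $k(n)$ items on inputs of size $n$. Then
\[
\sum_{j\ge\log(1/\eps)}\frac1{k(2^j)+2}\le96\,\eps .
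\]
\end{theorem}
\begin{proof}
At the cost of two more items, assume that the sketch always keeps the minimum and the maximum.
Start from a single item, and obtain the state for $2^{j+1}$ items by merging two copies of the state for $2^j$ items.
The stored items of the copies are distinct and are interleaved in a pattern chosen below.
Attach weights $p_i,q_i$ to the stored items as in Section~\ref{sec:det}, applying the deletion rule to every item that the sketch discards, loose or not.
The inequalities $Q_i\ge P_i$ and $P_i-Q_{i-1}\le1$ are preserved, as they were there.

We claim that, for any increasing real values of the stored items and any $x$ strictly inside gap $i$, there is an input leading to this state with $R(x)=P_i$, and another with $R(x)=Q_i$.
This is clear for one item.
For a merge, give values to the discarded items, respecting the chosen interleaving.
Put those in gap $i$ all above $x$ to obtain $P_i$, or all below $x$ to obtain $Q_i$, and apply induction to the two copies.
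The sketch gives the same answer on both inputs, so $Q_i-P_i\le2\eps n$.

Represent a state on $n$ items with $m$ stored items by a path $\varphi$ on $[0,2n]$.
It starts at $0$ and, for $i=1,\ldots,m$, takes $p_i$ unit steps down and then $q_i$ unit steps up.
Its height at gap $i$ is $Q_i-P_i$. So $\varphi(2n)=0$ and $-1\le\varphi\le2\eps n$.
A deletion exchanges a run of down steps with the following run of up steps, which only raises the path.
Let $A=\int\varphi$, let $F$ be the least concave majorant of $\varphi$, and let $E=\int(F-\varphi)$.

Since $F$ is concave and $0\le F\le2\eps n$, we have $|F'|\le1/2$ on an interval of length at least $2n-8\eps n\ge n$.
The corners of $\varphi$ split this interval into at most $2m$ pieces.
On a piece of length $\lambda$, the function $F-\varphi$ is nonnegative and monotone, with slope at least $1/2$ in absolute value, so its integral is at least $\lambda^2/4$.
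By Cauchy--Schwarz, $E\ge n^2/(8m)$.

The corners of $F$ are local maxima of $\varphi$, which are gaps. They split the stored items into blocks.
Interleave the two copies block by block: the first block of the first copy, the first block of the second copy, and so on.
Consider a block of length $\lambda$ along which $F$ goes from $F_0$ to $F_1$.
In the path of the union, its first copy is lifted by $F_0$ and its second by $F_1$, which adds $\lambda(F_0+F_1)$ to the area.
So the union has area $2A+2\int F=4A+2E$, and deletions do not reduce it.

Let $\alpha_j=A/n^2$ for the state with $n=2^j$. We have shown that
\[
\alpha_{j+1}\ge\alpha_j+\frac1{16(k(2^j)+2)} .
\]
On the other hand, $-2\eps\le-2/n\le\alpha_j\le4\eps$ whenever $n=2^j\ge1/\eps$. Summing over these $j$ proves the theorem.
\end{proof}

Up to constant factors and a shift of the index, this is the condition of Theorem~\ref{thm:det}(ii).
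The series diverges if $k(n)=O((1/\eps)\log(\eps n))$.
So if $\eps$ is fixed and no bound on $n$ is given, no deterministic comparison based sketch of the size of GK is mergeable. In this setting, the conjecture of Agarwal et al.\ \cite{ACHPWY} holds.

\section{Discussion}
In the comparison model, mergeability costs only a constant factor in space, provided that the sketch either has a fixed positive failure probability or is given a bound on $n$.
For a deterministic sketch with no such bound, Theorems~\ref{thm:det}(ii) and~\ref{thm:unknown} give the additional cost.
The constants in the lower bound, including the threshold $\eps\le1/240$, have not been optimized, and neither has the running time of a merge.
Outside the comparison model, Gupta, Singhal and Wu \cite{GSW} ask whether their deterministic sketch of $O(1/\eps)$ words can be made mergeable. Our results do not answer that question.

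\begin{thebibliography}{99}\small

\bibitem{ACHPWY} P.~K. Agarwal, G.~Cormode, Z.~Huang, J.~M. Phillips, Z.~Wei and K.~Yi. Mergeable summaries. \emph{ACM Trans. Database Syst.} 38(4), 2013.

\bibitem{AJPS} S.~Assadi, N.~Joshi, M.~Prabhu and V.~Shah. Generalizing Greenwald-Khanna streaming quantile summaries for weighted inputs. ICDT 2023. arXiv:2303.06288.

\bibitem{BSS} J.~Batson, D.~A. Spielman and N.~Srivastava. Twice-Ramanujan sparsifiers. \emph{SIAM J. Comput.} 41(6), 2012.

\bibitem{CV} G.~Cormode and P.~Vesel\'y. A tight lower bound for comparison-based quantile summaries. PODS 2020. arXiv:1905.03838.

\bibitem{DV} T.~Domes and P.~Vesel\'y. Almost optimal relative error streaming quantiles with full mergeability. arXiv:2610.18347, 2026.

\bibitem{FO} D.~Felber and R.~Ostrovsky. A randomized online quantile summary in $O(\frac1\eps\log\frac1\eps)$ words. APPROX/RANDOM 2015. arXiv:1503.01156.

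\bibitem{Freedman} D.~A. Freedman. On tail probabilities for martingales. \emph{Ann. Probab.} 3(1), 1975.

\bibitem{GK} M.~Greenwald and S.~Khanna. Space-efficient online computation of quantile summaries. SIGMOD 2001.

\bibitem{GK04} M.~Greenwald and S.~Khanna. Power-conserving computation of order-statistics over sensor networks. PODS 2004.

\bibitem{GSWY} E.~Gribelyuk, P.~Sawettamalya, H.~Wu and H.~Yu. Simple \& optimal quantile sketch: combining Greenwald-Khanna with Khanna-Greenwald. PODS 2024.

\bibitem{GSW} M.~Gupta, M.~Singhal and H.~Wu. Optimal quantile estimation: beyond the comparison model. FOCS 2024. arXiv:2404.03847.

\bibitem{HT} R.~Y.~S. Hung and H.~F. Ting. An $\Omega(\frac1\eps\log\frac1\eps)$ space lower bound for finding $\eps$-approximate quantiles in a data stream. FAW 2010.

\bibitem{KLL} Z.~Karnin, K.~Lang and E.~Liberty. Optimal quantile approximation in streams. FOCS 2016. arXiv:1603.05346.

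\bibitem{MRL} G.~S. Manku, S.~Rajagopalan and B.~G. Lindsay. Approximate medians and other quantiles in one pass and with limited memory. SIGMOD 1998.

\bibitem{MP} J.~I. Munro and M.~S. Paterson. Selection and sorting with limited storage. \emph{Theoret. Comput. Sci.} 12(3), 1980.

\bibitem{SBAS} N.~Shrivastava, C.~Buragohain, D.~Agrawal and S.~Suri. Medians and beyond: new aggregation techniques for sensor networks. SenSys 2004.

\end{thebibliography}

\end{document}
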